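# Large solutions of quasi-linear SPDEs in the full sub-critical regime: a priori bounds and global stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the renormalized form of $\partial_tu-a(u)\Delta u=\xi$ with $\xi\in C^{\alpha-2}$ and $\alpha>0$ arbitrarily small. Given a model indexed by multi-indices, Otto, Sauer, Smith and Weber obtained interior estimates for solutions with small supremum norm. We remove the smallness assumption. We then show that solutions of the Cauchy problem on $\mathbb R^d$ satisfy bounds on every finite time interval and depend locally Lipschitz continuously on the initial datum and the model. The data may be large and may grow slowly in space. No estimate depends on the size of the counter-term.

## 1. Introduction

We consider the equation
$$\partial_tu-a(u)\Delta u=\xi \tag{1.1}$$
for a scalar function of $(t,x)\in\mathbb R\times\mathbb R^d$, with $a$ uniformly elliptic. The forcing is qualitatively smooth, but it is controlled only in the parabolic Hölder space $C^{\alpha-2}$, $\alpha\in(0,1)$. At this regularity the product $a(u)\Delta u$ is singular, and a counter-term $h(u)$ has to be added.

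The first solution theories for (1.1) concerned $\alpha>\frac23$ [OW1, FG, BDH]. Rougher noises were treated by regularity structures [Hai] in [GH, Ger]. For arbitrarily small $\alpha$, Otto, Sauer, Smith and Weber [OSSW] introduced a model indexed by multi-indices, identified a local counter-term, and proved interior estimates under the assumption $\|u\|_\infty\le\varepsilon$. That model was constructed in [LOTT], and its convergence was studied in [Tem]. A short-time theory for all $\alpha>0$ was developed in [BHK]. It takes a variable-coefficient model as input (see [BSS] for such models), and its counter-term is not in general known to be a function of $u$ alone.

Less is known for large solutions. Global well-posedness for a class of quasi-linear equations with space-time white noise in $d=1$ is obtained in [BGN] by a reduction to Itô calculus. Bounds for porous medium equations are proved in [TW]. In the full sub-critical regime, global bounds were recently found for two semi-linear equations on the torus: the generalized parabolic Anderson model [ES] and the generalized KPZ equation [SS]. Continuity in a multi-index model was established for the $\Phi^4$ equation in [BOS]. To our knowledge, neither large-data bounds nor global stability were available for (1.1) in the full sub-critical regime. We prove both. As in [OSSW], the arguments are deterministic and the model is an input.

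We write $\mathbf x=(t,x)$, $\mathbf y=(s,y)$, and $z$ for the spatial part of $\mathbf z$. We set
$$|\mathbf x|=\max\{\sqrt{|t|},|x|\},\qquad Q_r(\mathbf x)=[t-r^2,t]\times\bar B_r(x),\qquad Q_r=Q_r(0).$$
Fix $n\ge2$, $\alpha\in(\frac2{n+1},\frac2n)$, $\Lambda\in(0,1)$ and $I=[\Lambda,\Lambda^{-1}]$.

The following algebraic objects are those of [OSSW]. A multi-index $\beta=(\beta_x,\beta(1),\beta(2),\dots)$ has $\beta_x\in\mathbb N_0^d$ and finitely many non-zero entries. Put
$$|\beta|_s=\sum_kk\beta(k),\qquad \langle\beta\rangle=|\beta|_s+1_{\beta_x=0},\qquad|\beta|=\alpha\langle\beta\rangle+|\beta_x|.$$
The set $\mathsf B=\{\beta:|\beta|<2,\ \langle\beta\rangle\ge1\}$ is finite, and its elements satisfy $|\beta_x|\le1$ and $|\beta|_s\le n-1$. Let $\mathsf T$ be the algebra of polynomials $\tau=\sum\tau_\beta\mathsf z^\beta$ in $\mathsf z_x\in\mathbb R^d,\mathsf z_1,\mathsf z_2,\dots$ whose coefficients are smooth functions of $a_0\in I$. Let $\mathsf P$ delete all monomials with $|\beta|\ge2$, and let
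$$D^{(0)}=\mathsf z_1\partial_{a_0}+\sum_{k\ge1}(k+1)\mathsf z_{k+1}\partial_{\mathsf z_k},\qquad D^{(1)}=\nabla_{\mathsf z_x}.$$
A *model* for a smooth function $\xi$ on a closed cylinder or slab consists of data satisfying two assumptions.

**Assumption 1.** For each base point $\mathbf x$ we are given
$$\Pi_{\mathbf x}(\mathbf y)=\mathsf z_x\cdot(y-x)+\sum_{\beta\in\mathsf B}\Pi_{\mathbf x\beta}(\mathbf y)\mathsf z^\beta\in\mathsf T .$$
The coefficients and their derivatives $\partial_s,\nabla_y,\nabla_y^2$ are continuous in $(\mathbf x,\mathbf y)$ with values in $C^\infty(I)$. There is $q=\mathsf Pq\in\mathsf T$, independent of $\mathsf z_x$ and of $\mathbf x$, such that
$$\big((\partial_t-a_0\Delta)\Pi_{\mathbf x}\big)(\mathbf x)=\xi(\mathbf x)-q. \tag{1.2}$$

**Assumption 2.** Let $\tau^{(0)}_{\mathbf{yx}}=\Pi_{\mathbf x}(\mathbf y)$. There are $\tau^{(1)}_{\mathbf{yx}}\in\mathsf T^d$, with non-zero components only for $1<|\beta|<2$, such that
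$$\Pi_{\mathbf x}=\Pi_{\mathbf x}(\mathbf y)+\mathsf P\Gamma_{\mathbf{yx}}\Pi_{\mathbf y},\qquad \Gamma_{\mathbf{yx}}=\sum_{k\ge0,\ \mathfrak a\in\mathbb N_0^d}\frac{(\tau^{(0)}_{\mathbf{yx}})^k(\tau^{(1)}_{\mathbf{yx}})^{\mathfrak a}}{k!\,\mathfrak a!}(D^{(0)})^k(D^{(1)})^{\mathfrak a}. \tag{1.3}$$
For bounded sets $D$, the following quantity is finite:
$$[\Pi]_D=\max_{m=0,1}\ \max_{\beta\in\mathsf B}\ \sup_{\mathbf x,\mathbf y\in D,\ 0<|\mathbf x-\mathbf y|\le2}|\mathbf x-\mathbf y|^{m-|\beta|}\,\|\tau^{(m)}_{\mathbf{yx}\beta}\|_{C^{n+1}(I)}.$$

The distance $[\Pi^1-\Pi^2]_D$ of two models is defined by the same formula, applied to the differences of the $\tau^{(m)}$. With $da(v)^\beta=\prod_{k\ge1}(a^{(k)}(v)/k!)^{\beta(k)}$, the renormalized equation is
$$\partial_tu-a(u)\Delta u+h(u)=\xi+c,\qquad h(v)=\sum_\beta da(v)^\beta q_\beta(a(v)), \tag{1.4}$$
where $c\in\mathbb R$. The Gubinelli derivative of $u$ is
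$$\nu(\mathbf x)=\nabla u(\mathbf x)-\sum_{|\beta|<1}da(u(\mathbf x))^\beta\,\nabla\Pi_{\mathbf x\beta}\big(\mathbf x;a(u(\mathbf x))\big).$$

These are the assumptions of [OSSW], restricted to homogeneities below $2$ and without analyticity in $a_0$. Continuity in the base point follows there from (1.3). The constant $c$ accounts for the free constant $q_0$ of that paper. We do not consider the further affine corrections mentioned there in a footnote.

A constant is *universal* if it depends only on $d,\alpha,\Lambda$, and $\lesssim$ denotes an inequality up to such a constant. A solution on a closed cylinder is of class $C^{1,2}$ up to the boundary.

**Main Theorem 1.** *Let $a\in C^n(\mathbb R)$ take values in $I$, with $|a^{(k)}|\le\Lambda^{-1}$ for $1\le k\le n$. There is a universal $N$ with the following property. Let $u$ be any solution of (1.4) on $Q_1$, and set $M=\operatorname{osc}_{Q_1}u$ and $[\Pi]=[\Pi]_{Q_1}$. Then for $\mathbf x,\mathbf y\in Q_{1/2}$,*
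$$|u(\mathbf y)-u(\mathbf x)|\lesssim(1+M)^N(M+[\Pi])\,|\mathbf y-\mathbf x|^\alpha. \tag{1.5}$$
*More generally, for $\sigma\in[\alpha,2)$, with an implicit constant that also depends on $\sigma$,*
$$\begin{aligned}\Big|u(\mathbf y)-u(\mathbf x)-\sum_{|\beta|<\sigma}&\nu(\mathbf x)^{\beta_x}da(u(\mathbf x))^\beta\,\Pi_{\mathbf x\beta}\big(\mathbf y;a(u(\mathbf x))\big)\Big|\\&\lesssim(1+M)^N(M+[\Pi])(1+[\Pi])^{\frac\sigma\alpha-1}|\mathbf y-\mathbf x|^\sigma.\end{aligned} \tag{1.6}$$

For $\sigma>1$ the sum includes the term $\nu(\mathbf x)\cdot(y-x)$. For $M\le1$ these are the interior estimates of [OSSW], with one power of $[\Pi]$ fewer and with no information required at later times. We have not tried to optimize $N$.

The second theorem bounds $u$ by the data alone and compares different models. Consider (1.4) with $c=0$ on $S_T=[0,T]\times\mathbb R^d$, $T\ge1$. A *solution with datum $u_0$* is continuous on $S_T$, is of class $C^{1,2}$ for $t>0$, equals $u_0$ at $t=0$, and is $o(|x|)$ at infinity uniformly in $t$. Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $[\Pi]_x=[\Pi]_{[0,T]\times\bar B_1(x)}$.

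**Main Theorem 2.** *Assume in addition that $a\in C^{n+1}$ with $|a^{(n+1)}|\le\Lambda^{-1}$. There is a universal $\gamma_*\in(0,\alpha)$ such that the following holds for $0<\gamma\le\gamma_*$ and $0\le\mu\le\frac{\alpha\gamma}{20(N+1)}$. Suppose that, for some $K\ge1$,*
$$\|u_0\|_{C^\gamma(\bar B_1(x))}+[\Pi]_x\le K\langle x\rangle^\mu\qquad\text{for all }x\in\mathbb R^d. \tag{1.7}$$

1. *There is at most one solution with datum $u_0$. There is one under the qualitative condition $\xi=O(\langle x\rangle^{1/2})$.*

2. *The solution satisfies*
$$|u(t,x)|\lesssim(1+t)\big(KT^\mu\langle x\rangle^\mu\big)^{\frac2{\alpha-\mu}}, \tag{1.8}$$
*and, whenever $r\le1$ and $Q_r(\mathbf x)\subset S_T$,*
$$\operatorname{osc}_{Q_r(\mathbf x)}u\le C\langle x\rangle^{5(N+1)\mu/\alpha}\,r^\gamma. \tag{1.9}$$

3. *Let $u^1,u^2$ be the solutions for two sets of data $(u_0^i,\xi^i,q^i,\Pi^i)$ satisfying (1.7). Then*
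$$\sup_{S_T}e^{-2|x|}|u^1-u^2|\le C\sup_xe^{-|x|}\big(|u_0^1-u_0^2|(x)+[\Pi^1-\Pi^2]_x\big). \tag{1.10}$$

*Here $C$ depends only on $d,\alpha,\Lambda,\gamma,K,T$.*

The case $\mu=0$ includes the torus and gives at most linear growth in time. The case $\mu>0$ is the one relevant to stationary noise on $\mathbb R^d$. In (1.10) the counter-terms of the two equations may be far apart. The solution map therefore extends, on all of $[0,T]$, to limits of smooth models.

**Corollary 1.** *Let $a$ be as in Main Theorem 2, and let $u_0$ be bounded and uniformly Hölder continuous. Let $(\xi^j,q^j,\Pi^j)$ be random models on $S_T$ with $\xi^j=O(\langle x\rangle^{1/2})$ almost surely. Assume that*
$$\sup_{j}\sup_{k\in\mathbb Z^d}\mathbb E\,[\Pi^j]^p_{[0,T]\times B_{2d}(k)}<\infty\qquad\text{for all }p<\infty,$$
*and that $[\Pi^j-\Pi^l]_D\to0$ in probability as $j,l\to\infty$, for every bounded $D$. Then the solutions $u^j$ converge in $L^p(\Omega;C(D))$ for all $p<\infty$ and all compact $D\subset S_T$. Two such sequences whose models have the same limit give the same limiting solution.*

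Stochastic estimates and convergence of the models are proved in [LOTT, Tem] in annealed form, under a spectral gap assumption. We do not carry out the Kolmogorov argument leading from annealed to pathwise norms, and so state the latter as hypotheses.

### 1.1 Outline of the argument

Sections 2 and 3 treat solutions of small oscillation. They give a short independent proof of the small-data estimate, and the same proof estimates differences of solutions. The main output is that, where the oscillation is small and the model is very small, a mollification of $u$ almost solves $\partial_tf=a(u)\Delta f$.

Section 4 regards this as a linear equation with measurable coefficients. The Krylov–Safonov estimate then propagates small oscillation from one scale to the next, up to a scale that we control. Section 5 turns the same approximate equation into a maximum principle.

Several ingredients come from earlier work:

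- The jets $U_{\mathbf x}$, the three-point argument and the use of interpolation follow [OSSW]. Describing solutions through a family of local approximate solutions is in the spirit of Davie [Dav].
- The reconstruction argument is that of [Hai, OW1], with the kernel of Moinat and Weber [MW], who also apply a maximum principle to a mollified singular equation.
- For equations in divergence form, the De Giorgi–Nash theorem plays a role in [OW2] similar to that of the Krylov–Safonov estimate here.
- Comparison with solutions that start from constants is the idea of Esquivel and Schwarzfischer [ES]. Lemma 4 is a local, quasi-linear version of it.
- Time-dependent exponential weights are taken from Hairer and Labbé [HL].

We use three classical facts, for which we refer to [KS] and [Lie].

**(C1)** There is $\gamma_0=\gamma_0(d,\Lambda)\in(0,1)$ such that, for $f\in C^{1,2}(Q_1)$, measurable $\mathsf a:Q_1\to I$ and $r\le1$,
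$$\operatorname{osc}_{Q_r}f\lesssim r^{\gamma_0}\Big(\operatorname{osc}_{Q_1}f+\sup_{Q_1}|(\partial_t-\mathsf a\Delta)f|\Big).$$

**(C2)** For constant $a_0\in I$, $1<p<\infty$ and $r<r'$, the $W^{2,1}_p(Q_r)$-norm of $f$ is controlled by the $L^p(Q_{r'})$-norms of $f$ and $(\partial_t-a_0\Delta)f$. For $p>d+2$, $W^{2,1}_p$ embeds into the parabolic Hölder space of order $2-\frac{d+2}p$.

**(C3)** The Dirichlet problem for (1.4) on a cylinder, with Hölder continuous data on the parabolic boundary, has a continuous solution that is $C^{1,2}$ away from that boundary. (Since $h$ is bounded and Lipschitz, this follows from the global Krylov–Safonov estimate, linear Schauder theory and Schauder's fixed point theorem.) We use this only qualitatively.

## 2. Local expansions

Define $\kappa$ by
$$2+2\kappa=\min\{\alpha J+l:\ J\ge1,\ l\ge0\text{ integers},\ \alpha J+l\ge2\}.$$
Since $2/\alpha\notin\mathbb N$, we have $0<\kappa\le\alpha/2$. Put $\eta=\max\{\sigma,2-\kappa/2\}$ and $\zeta=1+\eta/2$, so that
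$$1<\eta<\zeta<2,\qquad\eta+\alpha\ge2+\kappa,\qquad\eta(1+\kappa/2)\ge2. \tag{2.1}$$
Until the end of Section 4, constants may also depend on $\sigma$.

### 2.1 Scaling

Let $S$ be the parabolic dilation from $Q_1$ onto $Q_r(\mathbf x_0)$, $r\le1$. The substitution $\mathsf z_x\mapsto\mathsf z_x/r$ in (1.3) shows that
$$\hat\tau^{(m)}_{\mathbf{yx}\beta}=r^{m-|\beta_x|}\tau^{(m)}_{S\mathbf y\,S\mathbf x\,\beta}$$
defines a model for $r^2\xi\circ S$, with $\hat q=r^2q$. The function $u\circ S$ solves the corresponding equation, with the same $a$ and with $\hat c=r^2c$. Moreover,
$$\hat\nu=r\,\nu\circ S,\qquad[\hat\Pi]_{Q_1}\le r^\alpha[\Pi]_{Q_r(\mathbf x_0)}.$$

### 2.2 Pairs

Lemmas 1 and 2 and Proposition 1 below are proved in two settings at once.

In the *scalar setting*, $\|v\|=|v|$ and $\{v\}=0$.

In the *pair setting*, $a$ is as in Main Theorem 2 and a number $\delta>0$ is fixed. Each of $u,\Pi,\xi,q,c$ stands for a pair of such objects, and all operations act componentwise. For $v=(v^1,v^2)$ we put
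$$\{v\}=\delta^{-1}|v^1-v^2|,\qquad\|v\|=\max_i|v^i|+\{v\}.$$
Oscillations and $[\Pi]$ are measured in this norm. It satisfies $\|vw\|\le\|v\|\|w\|$, and no constant below depends on $\delta$.

For a coefficient $\tau_\beta$, let $\phi(v)=da(v)^\beta\tau_\beta(a(v))$. In both settings,
$$\|\phi^{(k)}(v)\|\lesssim\|\tau_\beta\|_{C^{n+1}(I)}\qquad\text{if }k+|\beta|_s\le n\text{ and }\{v\}\lesssim1. \tag{2.2}$$
Indeed, $\phi^{(k)}$ contains derivatives of $a$ and $\tau_\beta$ of order at most $n$. For pairs, one further derivative controls the difference of the two components.

### 2.3 Change of base point

Set
$$g(v,p).\tau=\sum_\beta p^{\beta_x}da(v)^\beta\tau_\beta(a(v)).$$
This is multiplicative in $\tau$, and the chain rule gives $\partial_v(g.\tau)=g.D^{(0)}\tau$ and $\nabla_p(g.\tau)=g.D^{(1)}\tau$. The local expansion with value $v$ and slope $p$ at $\mathbf x$ is
$$\Phi_{\mathbf x}(v,p;\mathbf y)=v+g(v,p).\Pi_{\mathbf x}(\mathbf y)=:v+p\cdot(y-x)+\Psi_{\mathbf x}(v,p;\mathbf y).$$

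**Lemma 1.** *Let $[\Pi]=[\Pi]_{Q_1}\le1$ and $\{v\},\{v'\}\lesssim1$. Let $\mathbf x,\mathbf y,\mathbf z\in Q_1$ satisfy $|\mathbf x-\mathbf y|,|\mathbf z-\mathbf y|\le r\le1$. Then*
$$\|\Psi_{\mathbf y}(v,p;\mathbf z)\|\lesssim[\Pi]r^\alpha(1+r\|p\|). \tag{2.3}$$
*If also $\|p\|,\|p'\|\lesssim1$, then*
$$\|\Psi_{\mathbf y}(v,p;\mathbf z)-\Psi_{\mathbf y}(v',p';\mathbf z)\|\lesssim[\Pi]r^\alpha\big(\|v-v'\|+r\|p-p'\|\big), \tag{2.4}$$
*and, with $\bar v=\Phi_{\mathbf x}(v,p;\mathbf y)$ and $\bar p=p+g(v,p).\tau^{(1)}_{\mathbf{yx}}$,*
$$\|\Phi_{\mathbf x}(v,p;\mathbf z)-\Phi_{\mathbf y}(\bar v,\bar p;\mathbf z)\|\lesssim[\Pi]r^{2+\kappa}. \tag{2.5}$$

*Proof.* The function $\Psi$ is affine in $p$. Its terms without $p$ have homogeneity at least $\alpha$, and those with $p$ at least $1+\alpha$. So (2.2) gives (2.3) and (2.4). It also gives $\|\bar v-v\|\lesssim r^\alpha$, $\{\bar v\}\lesssim1$ and $\|\bar p\|\lesssim1$.

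For (2.5), fix $\beta_0\in\mathsf B$, and put $\tau=\Pi_{\mathbf y\beta_0}(\mathbf z)\mathsf z^{\beta_0}$ and $k_0=n-|\beta_0|_s$. Expand $g(\bar v,\bar p).\tau$ about $(v,p)$. The expansion in $p$ is exact, and in $v$ we use Taylor's formula with integral remainder of order $k_0$. By (2.2) the remainder is $O([\Pi]r^{|\beta_0|+k_0\alpha})$, and $|\beta_0|+k_0\alpha\ge(n+1)\alpha\ge2+\kappa$. Since $\bar v-v=g.\tau^{(0)}_{\mathbf{yx}}$ and $\bar p-p=g.\tau^{(1)}_{\mathbf{yx}}$, multiplicativity yields
$$g(\bar v,\bar p).\tau=g(v,p).\!\!\sum_{k<k_0,\ |\mathfrak a|\le1}\!\frac1{k!}(\tau^{(0)}_{\mathbf{yx}})^k(\tau^{(1)}_{\mathbf{yx}})^{\mathfrak a}(D^{(0)})^k(D^{(1)})^{\mathfrak a}\tau+O([\Pi]r^{2+\kappa}). \tag{2.6}$$

Multiply out, choosing components $\beta_1,\dots,\beta_{k+|\mathfrak a|}$ from the factors $\tau^{(0)}_{\mathbf{yx}}$ and $\tau^{(1)}_{\mathbf{yx}}$. By (2.2), each non-zero term contributes $O([\Pi]r^{\alpha J+l})$, where
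$$J=\sum_{i\ge0}\langle\beta_i\rangle\ge1,\qquad l=\sum_{i\ge0}|\beta_{i,x}|-|\mathfrak a|\ge0.$$
The operator $D^{(0)}$ raises $|\cdot|_s$ by one, and $\langle\beta_i\rangle=|\beta_i|_s+1-|\beta_{i,x}|$. Hence all monomials $\mathsf z^\beta$ of this term satisfy $|\beta_x|=l$ and $|\beta|_s=J+l-1$. For $l\le1$ this means $|\beta|=\alpha J+l$. For $l\ge2$, both $|\beta|$ and $\alpha J+l$ are at least $2$.

Thus $\mathsf P$ deletes exactly the terms with $\alpha J+l\ge2$, and these are $O([\Pi]r^{2+\kappa})$ by the definition of $\kappa$. The terms of $\Gamma_{\mathbf{yx}}\tau$ with $k\ge k_0$ have $|\beta|_s\ge n$, so $\mathsf P$ deletes them too. Therefore
$$g(\bar v,\bar p).\tau=g(v,p).\mathsf P\Gamma_{\mathbf{yx}}\tau+O([\Pi]r^{2+\kappa}).$$
For $\tau=\mathsf z_x\cdot(z-y)$ this identity holds without error. Summing over the components of $\Pi_{\mathbf y}(\mathbf z)$ and using (1.3) proves (2.5). ∎

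## 3. Jets of small oscillation

For a solution $u$ on $Q_1$, define
$$U_{\mathbf x}=u-\Phi_{\mathbf x}(u(\mathbf x),\nu(\mathbf x);\cdot),\qquad\mathcal L_{\mathbf x}=\partial_t-a(u(\mathbf x))\Delta .$$
Since $\nabla\Pi_{\mathbf x\beta}(\mathbf x)=0$ for $|\beta|>1$, both $U_{\mathbf x}$ and $\nabla U_{\mathbf x}$ vanish at $\mathbf x$. Hence $U_{\mathbf x}(\mathbf y)=O(|\mathbf y-\mathbf x|^2)$ uniformly on $Q_1$, with a constant that we do not control. By (1.2), equation (1.4) becomes
$$(\mathcal L_{\mathbf x}U_{\mathbf x})(\mathbf x)=c. \tag{3.1}$$
The counter-term has disappeared.

Let $Z_1,Z_2,\dots$ be independent random points whose common density is smooth, supported in $Q_1$ and even in space. Write $\lambda\cdot\mathbf x=(\lambda^2t,\lambda x)$, and define
$$f_\lambda(\mathbf x)=\mathbb Ef\Big(\mathbf x+\sum_{j\ge1}(2^{-j}\lambda)\cdot Z_j\Big).$$
This is an average of $f$ over $Q_\lambda(\mathbf x)$ against a smooth non-negative kernel at scale $\lambda$. It preserves *affine* functions, by which we always mean affine functions of the space variable. Moreover, $f_\lambda(\mathbf x)$ is an average of $f_{\lambda/2}(\mathbf y)$ over $\mathbf y\in Q_{\lambda/2}(\mathbf x)$.

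### 3.1 Reconstruction and integration

**Lemma 2.** *There is a universal $\varepsilon_0\in(0,1]$ with the following property. Let $A\le\varepsilon_0$, $[\Pi]_{Q_1}\le A$ and $\{u\}\le1$. Suppose that*
$$\|\nu(\mathbf x)\|\le A,\qquad\|U_{\mathbf x}(\mathbf y)\|\le A|\mathbf y-\mathbf x|^\eta\qquad\text{for }\mathbf x,\mathbf y\in Q_1\text{ with }s\le t.$$
*Then*
$$\|U_{\mathbf y}(0)\|\lesssim A|\mathbf y|^\eta\quad(\mathbf y\in Q_{1/2}), \tag{3.2}$$
$$\|(\mathcal L_{\mathbf x}U_{\mathbf x})_\lambda(\mathbf x)-c\|\lesssim A\lambda^\kappa\quad(Q_\lambda(\mathbf x)\subset Q_1), \tag{3.3}$$
$$\|U_0(\mathbf y)\|\lesssim A|\mathbf y|^\zeta\quad(\mathbf y\in Q_1). \tag{3.4}$$

*Proof.* **Step 1 (three points).** Let $Q_{2r}(\mathbf x)\subset Q_1$ and $\mathbf y\in Q_r(\mathbf x)$. Define $\bar v,\bar p$ as in Lemma 1, starting from $(v,p)=(u(\mathbf x),\nu(\mathbf x))$. Then $u(\mathbf y)-\bar v=U_{\mathbf x}(\mathbf y)$. Put
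$$\ell(\mathbf z)=U_{\mathbf x}(\mathbf y)+(\nu(\mathbf y)-\bar p)\cdot(z-y).$$
For $\mathbf z\in Q_1$ with $|\mathbf z-\mathbf y|\le r$, (2.5) and (2.4) give
$$\|(U_{\mathbf x}-U_{\mathbf y}-\ell)(\mathbf z)\|\lesssim Ar^{2+\kappa}+Ar^\alpha\big(Ar^\eta+r\|\nu(\mathbf y)-\bar p\|\big).$$
Take $\mathbf z=\mathbf y+(0,re_i)$ for $i=1,\dots,d$, and absorb the last term using $A\le\varepsilon_0$. This gives $r\|\nu(\mathbf y)-\bar p\|\lesssim Ar^\eta$. By (2.1), for all $\mathbf z$ as above,
$$\|\ell(\mathbf z)\|\lesssim Ar^\eta,\qquad\|(U_{\mathbf x}-U_{\mathbf y}-\ell)(\mathbf z)\|\lesssim Ar^{2+\kappa}. \tag{3.5}$$
The choice $\mathbf z=\mathbf x=0$, $r=|\mathbf y|$ proves (3.2).

**Step 2 (reconstruction).** In the situation of Step 1,
$$\mathcal L_{\mathbf x}U_{\mathbf x}-\mathcal L_{\mathbf y}U_{\mathbf y}=\mathcal L_{\mathbf y}(U_{\mathbf x}-U_{\mathbf y}-\ell)+\big(a(u(\mathbf y))-a(u(\mathbf x))\big)\Delta U_{\mathbf x}.$$
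By the hypotheses and (2.3), $\|u(\mathbf y)-u(\mathbf x)\|\lesssim r^\alpha$, so the same bound holds for the increment of $a(u)$. Mollify, and move the derivatives onto the kernel. By (3.5) and (2.1),
$$\|(\mathcal L_{\mathbf x}U_{\mathbf x}-\mathcal L_{\mathbf y}U_{\mathbf y})_\lambda(\mathbf y)\|\lesssim A\lambda^{-2}r^{2+\kappa}\qquad\text{for }\lambda\le r. \tag{3.6}$$
Let $e(\lambda)$ be the supremum over $\mathbf x$ of the left side of (3.3). The averaging property of the kernel, and (3.6) with both scales equal to $\lambda/2$, give $e(\lambda)\le e(\lambda/2)+CA\lambda^\kappa$. By (3.1) and continuity, $e(\lambda)\to0$ as $\lambda\to0$. This proves (3.3). Taking $\mathbf x=0$ and $\lambda=1$ there, we also find $\|c\|\lesssim A$.

**Step 3 (approximation).** Let $r\le\frac12$, $\lambda=r^{1+\kappa/2}$ and $V=(U_0)_\lambda$. We claim that
$$\|\mathcal L_0V\|\lesssim A,\qquad\|V-U_0\|\lesssim Ar^2\qquad\text{on }Q_r. \tag{3.7}$$
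The first bound follows from (3.6) with $\mathbf x=0$, (3.3) and $\|c\|\lesssim A$. For the second, fix $\mathbf y\in Q_r$. By (3.5), $U_0=U_{\mathbf y}+\ell+O(Ar^{2+\kappa})$ on $Q_\lambda(\mathbf y)$. Since $\ell_\lambda=\ell$, we get $\|(V-U_0)(\mathbf y)\|\lesssim A\lambda^\eta+Ar^{2+\kappa}$. Finally, $\lambda^\eta\le r^2$ by (2.1).

**Step 4 (integration).** Fix $\zeta'\in(\zeta,2)$. For $f\in C^{1,2}(Q_r)$ and $\theta\le\frac12$, (C2) gives
$$\inf_{\ell\text{ affine}}\sup_{Q_{\theta r}}\|f-\ell\|\lesssim\theta^{\zeta'}\sup_{Q_r}\big(\|f\|+r^2\|\mathcal L_0f\|\big). \tag{3.8}$$
For pairs, first apply (C2) to each component. Then apply it to $f^1-f^2$, using $\{u\}\le1$ and
$$\mathcal L_0^1(f^1-f^2)=\mathcal L_0^1f^1-\mathcal L_0^2f^2+\big(a(u^1(0))-a(u^2(0))\big)\Delta f^2.$$
In each case $\ell$ is the affine Taylor polynomial at $0$, which is linear in $f$. So (3.8) holds for pairs as well.

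Let $E(r)=\inf_\ell\sup_{Q_r}\|U_0-\ell\|$. Applying (3.8) to $V-\ell$ and using (3.7), we obtain
$$E(\theta r)\le C\theta^{\zeta'}E(r)+CAr^2.$$
Choose $\theta$ with $C\theta^{\zeta'}\le\frac12\theta^\zeta$, and iterate from $E(\frac12)\le A$. This gives $E(r)\lesssim Ar^\zeta$. Since $\zeta>1$, the optimal affine functions at dyadic scales converge to a single $\ell$ with $\|(U_0-\ell)(\mathbf y)\|\lesssim A|\mathbf y|^\zeta$. As $U_0$ vanishes to first order at $0$, we have $\ell=0$. ∎

### 3.2 Continuation in the scale

For $\mathbf x\in Q_1$ put $\operatorname{dist}_{\mathbf x}=1-|\mathbf x|$. This function is $1$-Lipschitz, and $Q_{\operatorname{dist}_{\mathbf x}}(\mathbf x)\subset Q_1$.

**Proposition 1.** *There is a universal $\varepsilon_1\in(0,1]$ with the following property. Let $u$ be a solution on $Q_1$ with $\{u\}\le1$ and*
$$\operatorname{osc}_{Q_1}u+[\Pi]_{Q_1}\le\omega\le\varepsilon_1.$$
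*Then for $\mathbf y\in Q_{1/8}$ and $\lambda\le\frac18$,*
$$\|\nu(0)\|\lesssim\omega,\qquad\|U_0(\mathbf y)\|+\|U_{\mathbf y}(0)\|\lesssim\omega|\mathbf y|^\eta, \tag{3.9}$$
$$\|(u_\lambda-u)(0)\|+\|\mathcal L_0u_\lambda(0)-c\|\lesssim\omega\lambda^\kappa+[\Pi]_{Q_1}\lambda^{-2}. \tag{3.10}$$

*Proof.* We may assume $\omega>0$. Let $A=C_0\omega$ with $C_0\ge1$ to be chosen, and let $\varepsilon_1=\varepsilon_0/C_0$. Call $\theta\in(0,1]$ *good* if, for every $\mathbf x$ with $r:=\theta\operatorname{dist}_{\mathbf x}>0$,
$$r\|\nu(\mathbf x)\|\le A,\qquad\|U_{\mathbf x}(\mathbf y)\|\le A(|\mathbf y-\mathbf x|/r)^\eta\quad\text{for }\mathbf y\in Q_r(\mathbf x).$$
Since $\eta<2$, all sufficiently small $\theta$ are good.

Let $\theta$ be good and fix $\mathbf x$. Every $\mathbf x'\in Q_{r/4}(\mathbf x)$ satisfies $\theta\operatorname{dist}_{\mathbf x'}\ge\frac34r$. Hence Lemma 2 applies after rescaling $Q_{r/4}(\mathbf x)$ to $Q_1$. In particular,
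$$\|U_{\mathbf x}(\mathbf y)\|\lesssim A(|\mathbf y-\mathbf x|/r)^\zeta\qquad\text{on }Q_{r/4}(\mathbf x). \tag{3.11}$$
Suppose now that $\theta\le\frac12$. By (2.3) and the bound on the oscillation,
$$\|U_{\mathbf x}(\mathbf y)+\nu(\mathbf x)\cdot(y-x)\|\lesssim\omega\qquad\text{on }Q_{2r}(\mathbf x). \tag{3.12}$$
Let $\varrho\le\frac14$. Evaluating (3.11) and (3.12) at $\mathbf y=\mathbf x+(0,\varrho re_i)$ gives
$$r\|\nu(\mathbf x)\|\lesssim\omega\varrho^{-1}+A\varrho^{\zeta-1}.$$
Use (3.11) where $|\mathbf y-\mathbf x|\le\varrho r$, and use (3.12) with the last bound elsewhere. This gives
$$\|U_{\mathbf x}(\mathbf y)\|\lesssim\big(\omega\varrho^{-\eta}+A\varrho^{\zeta-\eta}\big)(|\mathbf y-\mathbf x|/r)^\eta\qquad\text{on }Q_{2r}(\mathbf x).$$
The implicit constants do not depend on $C_0$. Choosing first $\varrho$ small and then $C_0$ large, we see that $2\theta$ is good.

By induction, $\theta=1$ is good, so Lemma 2 applies on $Q_{1/4}$. This proves (3.9). For (3.10), write
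$$u=u(0)+\nu(0)\cdot y+\Psi_0(u(0),\nu(0);\cdot)+U_0$$
and use (2.3), (3.3) and (3.9). ∎

### 3.3 The mollified equation

We now return to real-valued solutions. Set $\varepsilon_2=\varepsilon_1/8$ and $\vartheta=\kappa/3$.

**Corollary 2.** *Let $r\le1$, $\pi\in(0,\varepsilon_2]$ and $\lambda=\pi^{1/3}/8$. All hypotheses below refer to $Q_r(\mathbf x)$.*

*(i) If $u$ is a solution with $\operatorname{osc}u\le\varepsilon_2$ and $r^\alpha[\Pi]\le\pi$, then at $\mathbf x$,*
$$|u-u_{\lambda r}|+r^2\big|(\partial_t-a(u)\Delta)u_{\lambda r}-c\big|\lesssim\pi^\vartheta.$$

*(ii) Let $a$ be as in Main Theorem 2, let $u^1,u^2$ be solutions with $c=0$, and set $w=u^1-u^2$. Suppose that, for some $b>0$,*
$$\operatorname{osc}u^i\le\pi,\qquad r^\alpha[\Pi^i]\le\pi,\qquad|w|\le b,\qquad r^\alpha[\Pi^1-\Pi^2]\le\pi b. \tag{3.13}$$
*Then at $\mathbf x$,*
$$|w-w_{\lambda r}|+r^2\big|(\partial_t-a(u^1)\Delta)w_{\lambda r}\big|\lesssim b\pi^\vartheta.$$

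*Proof.* Rescale to $Q_1$ and note that $\lambda^\kappa+\pi\lambda^{-2}\lesssim\pi^\vartheta$. Part (i) is then (3.10).

For (ii), use the pair setting with $\delta=4b/\varepsilon_1$. There $\{u\}\le1$, $\operatorname{osc}u\le\pi+\varepsilon_1/2$ and $[\Pi]\le3\pi$, so Proposition 1 applies with $\omega=\varepsilon_1$. The difference part of (3.10) reads
$$|w-w_\lambda|+|\mathcal L^1_0u^1_\lambda-\mathcal L_0^2u^2_\lambda|\lesssim b\pi^\vartheta\qquad\text{at }0.$$
It remains to observe that $|(\mathcal L_0^1-\mathcal L_0^2)u^2_\lambda(0)|\lesssim b\lambda^{-2}\operatorname{osc}u^2\lesssim b\pi^\vartheta$. ∎

## 4. Proof of Main Theorem 1

The function $\chi=(1+t)(1-|x|^2)$ vanishes on the parabolic boundary of $Q_1$. It satisfies
$$\chi(0)=1,\qquad(\partial_t-a_0\Delta)\chi\le C_\chi:=1+2d/\Lambda\quad\text{on }Q_1\text{ for }a_0\in I. \tag{4.1}$$
Let $L=C_1(1+M)^{1/\gamma_0}$, with $C_1\ge4$ a large universal constant, and let $\pi=L^{-2/\vartheta}\le\varepsilon_2$.

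**Step 1.** We claim that
$$\operatorname{osc}_{Q_1}u\le M\ \text{ and }\ [\Pi]_{Q_1}\le\pi\qquad\Longrightarrow\qquad\operatorname{osc}_{Q_{1/L}}u\le\varepsilon_2. \tag{4.2}$$
Call $\theta$ *good* if the oscillation of $u$ on $Q_{\theta\operatorname{dist}_{\mathbf x}}(\mathbf x)$ is at most $\varepsilon_2$ for every $\mathbf x\in Q_1$. Small $\theta$ are good by uniform continuity. It suffices to show that if $\theta\le1/L$ is good, then so is $2\theta$.

Fix $\mathbf x$ with $r:=\frac12\theta\operatorname{dist}_{\mathbf x}>0$. Each $\mathbf y\in Q_{Lr}(\mathbf x)$ satisfies $\theta\operatorname{dist}_{\mathbf y}\ge r$, so Corollary 2(i) applies on $Q_r(\mathbf y)$. Hence
$$|u-u_{\lambda r}|+r^2\big|(\partial_t-a(u)\Delta)u_{\lambda r}-c\big|\lesssim L^{-2}\qquad\text{on }Q_{Lr}(\mathbf x).$$
Rescale $Q_{Lr}(\mathbf x)$ to $Q_1$. Then $u_{\lambda r}$ becomes a function $f$ with
$$\operatorname{osc}f\le M,\qquad|(\partial_t-\mathsf a\Delta)f-c'|\le C,$$
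where $\mathsf a$ takes values in $I$ and $c'$ is a constant. If $c'>C$, the maximum principle and (4.1) give $f\ge\inf f+(c'-C)\chi/C_\chi$, so $c'\le C+C_\chi M$. The same argument applies to $-f$. Thus $|c'|\lesssim1+M$, and (C1) yields
$$\operatorname{osc}_{Q_{4r}(\mathbf x)}u\lesssim L^{-\gamma_0}(1+M)+L^{-2}\le2C_1^{-\gamma_0}.$$
For $C_1$ large, this oscillation is at most $\varepsilon_2$. Since $4r=2\theta\operatorname{dist}_{\mathbf x}$, this proves (4.2).

**Step 2.** For a general model, let
$$\rho=\frac1{2L}\Big(\frac\pi{1+[\Pi]}\Big)^{1/\alpha},\qquad\omega=\min\{\varepsilon_1,M+[\Pi]\}.$$
For $\mathbf x\in Q_{1/2}$, apply (4.2) after rescaling $Q_{L\rho}(\mathbf x)$. We obtain $\operatorname{osc}_{Q_\rho(\mathbf x)}u+\rho^\alpha[\Pi]\le\omega$, so Proposition 1 applies on each $Q_\rho(\mathbf x)$.

In particular $\rho|\nu|\lesssim\omega$ on $Q_{1/2}$. Fix $\mathbf x,\mathbf y\in Q_{1/2}$ and put $R=|\mathbf y-\mathbf x|/\rho$. It follows that, for each $|\beta|<2$, the term with index $\beta$ in the expansion (1.6) is $O(\omega R^{|\beta|})$.

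If $R\le\frac18$, apply (3.9) at the later of the two points to get $|U_{\mathbf x}(\mathbf y)|\lesssim\omega R^\eta$. Adding the terms with $\sigma\le|\beta|<2$, we bound the left side of (1.6) by $C\omega R^\sigma$.

If $R>\frac18$, we estimate term by term and get the bound $C(M+\omega)R^\sigma\lesssim(1+M)\omega R^\sigma$.

Finally, $\omega(1+[\Pi])\le2(M+[\Pi])$, and
$$\rho^{-1}\lesssim(1+M)^{N_0}(1+[\Pi])^{1/\alpha},\qquad N_0=\frac1{\gamma_0}\Big(1+\frac2{\alpha\vartheta}\Big).$$
This proves (1.6) with $N=1+2N_0$. The case $\sigma=\alpha$ is (1.5). ∎

## 5. Barriers and proof of Main Theorem 2

From now on $c=0$, $\sigma=\alpha$ and $\gamma_*=\alpha\vartheta$. We use the superadditive operator
$$\mathcal MW=\min_{a_0\in I}(\partial_t-a_0\Delta)W.$$

### 5.1 Touching by smooth functions

**Lemma 3.** *Let $r\le1$, $\pi\in(0,\varepsilon_2]$ and $W\in C^{1,2}(Q_r(\mathbf x))$. Suppose that $f-W$ attains its maximum over $Q_r(\mathbf x)$ at $\mathbf x$.*

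*(i) Let $f=\pm u$, where $u$ is a solution with $\operatorname{osc}u\le\varepsilon_2$ and $r^\alpha[\Pi]\le\pi$ on $Q_{2r}(\mathbf x)$. Then $r^2\inf_{Q_r(\mathbf x)}\mathcal MW\lesssim\pi^\vartheta$.*

*(ii) Let $f=\pm(u^1-u^2)$, where the solutions $u^i$ satisfy (3.13) on $Q_{2r}(\mathbf x)$. Then $r^2\inf_{Q_r(\mathbf x)}\mathcal MW\lesssim b\pi^\vartheta$.*

*Proof.* Corollary 2 provides $\bar f$ and an $I$-valued $\mathsf a$ with
$$|f-\bar f|+r^2|(\partial_t-\mathsf a\Delta)\bar f|\le E\qquad\text{on }Q_r(\mathbf x),$$
where $E=C\pi^\vartheta$ in case (i) and $E=Cb\pi^\vartheta$ in case (ii). The function
$$\mathbf y\mapsto(\bar f-W)(\mathbf y)-3Er^{-2}\big(|y-x|^2+t-s\big)$$
is larger at $\mathbf x$ than anywhere on the parabolic boundary. At its maximum point, its image under $\partial_s-\mathsf a\Delta$ is therefore non-negative. At that point $\mathcal MW\le(1+3C_\chi)Er^{-2}$. ∎

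The next lemma moves the smallness condition from $u$ to $W$.

**Lemma 4.** *There is a universal $\varepsilon_3\in(0,\varepsilon_2)$ with the following property. Let $u$ be any solution on $Q_r(\mathbf x)$, $r\le1$, and let $r^\alpha[\Pi]_{Q_r(\mathbf x)}\le\pi$ with $\pi\in(0,\varepsilon_3]$. Let $W\in C^{1,2}(Q_r(\mathbf x))$ satisfy $\operatorname{osc}W\le\varepsilon_3$. If $u-W$ or $-u-W$ attains its maximum at $\mathbf x$, then*
$$r^2\inf_{Q_r(\mathbf x)}\mathcal MW\lesssim\pi^\vartheta.$$

*Proof.* We treat $u-W$; the other case is symmetric. After rescaling and adding a constant to $W$, we have $u\le W$ on $Q_1$ and $u(0)=W(0)$.

By (C3), let $v$ solve (1.4) on $Q_1$ with boundary data $W$. Then
$$(\partial_t-a(v)\Delta)(u-v)=(a(u)-a(v))\Delta u-h(u)+h(v)=O(|u-v|),$$
so $u\le v$ by the classical maximum principle. In particular $v(0)\ge W(0)$.

**Step 1.** Let $\psi=(1+t)^{\gamma_*/2}+(1-|x|^2)^{\gamma_*}$. Then $0\le\psi\le2$, and direct differentiation gives
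$$\mathcal M\psi\gtrsim(1+t)^{\gamma_*/2-1}+(1-|x|)^{\gamma_*-2}. \tag{5.1}$$
Suppose that $\operatorname{osc}v\le\varepsilon_2$ on $Q^*=Q_1\cap\{t\le t_*\}$. Let $Z\in C^{1,2}(Q_1)$ satisfy $\mathcal MZ\ge0$, and suppose that for one choice of sign $\pm v\le Z$ on the parabolic boundary. We claim that, for a universal $C_2$,
$$\pm v\le Z+C_2\pi^\vartheta\psi\qquad\text{on }Q^*. \tag{5.2}$$

Otherwise the difference of the two sides has a positive maximum over $Q^*$ at a point $\mathbf y$ off the parabolic boundary. Let $\varrho=\frac14\min\{\sqrt{1+s},1-|y|\}$. By (5.1), $\mathcal M\psi\gtrsim\varrho^{\gamma_*-2}$ on $Q_\varrho(\mathbf y)$. Apply Lemma 3(i) with radius $\varrho$ and with $\pi\varrho^\alpha$ in place of $\pi$. It gives
$$C_2\pi^\vartheta\varrho^{\gamma_*}\lesssim(\pi\varrho^\alpha)^\vartheta=\pi^\vartheta\varrho^{\gamma_*},$$
which is false for $C_2$ large.

**Step 2.** Apply (5.2) to $v$ with $Z=\sup W$, and to $-v$ with $Z=-\inf W$. Whenever $\operatorname{osc}_{Q^*}v\le\varepsilon_2$, we obtain
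$$\operatorname{osc}_{Q^*}v\le\varepsilon_3+4C_2\varepsilon_3^\vartheta<\varepsilon_2,$$
provided $\varepsilon_3$ is small. This oscillation is continuous in $t_*$ and is at most $\varepsilon_3$ at $t_*=-1$. Hence $\operatorname{osc}_{Q_1}v\le\varepsilon_2$.

Suppose that $m=\inf\mathcal MW$ is positive. By (4.1) we may take $Z=W-m\chi/C_\chi$ and $t_*=0$ in (5.2). At the origin this gives
$$W(0)\le v(0)\le W(0)-m/C_\chi+2C_2\pi^\vartheta,$$
so $m\lesssim\pi^\vartheta$. ∎

### 5.2 A global barrier

**Lemma 5.** *There are universal $C_3\ge1$ and $\varepsilon_4>0$ with the following property. Given $B>0$, $v_0\in\mathbb R$ and $x_0\in\mathbb R^d$, let*
$$R=C_3T(1+B)^{1/2},\qquad\mathsf w(x)=\langle(x-x_0)/R\rangle.$$
*Let $u$ be a solution on $S_T$, and suppose that for all $x$,*
$$|u(0,x)-v_0|\le B\,\mathsf w(x),\qquad[\Pi]_x\le\varepsilon_4\min\{B^{1/\vartheta},B^{\alpha/2}\}\,\mathsf w(x)^{\alpha/2}. \tag{5.3}$$
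*Then $|u-v_0|\le W:=B(1+t+t^{\gamma_*/2})\,\mathsf w$ on $S_T$.*

*Proof.* For $C_3$ large, we have $|\nabla W|\le\sqrt B$ and $\Lambda^{-1}|\Delta W|\le B/2$. Since $\partial_tW\ge B\mathsf w\ge B$, it follows that $\mathcal MW\ge\frac12\partial_tW$.

Suppose that the conclusion fails. Since $u=o(|x|)$, one of the functions $\pm(u-v_0)-W$ attains a positive maximum at some $\mathbf x$, necessarily with $t>0$. Put
$$m=\partial_tW(\mathbf x),\qquad r=\min\big\{1,\ \tfrac12\sqrt t,\ (\varepsilon'/m)^{1/2}\big\}.$$
On $Q_r(\mathbf x)$, $\partial_tW$ is comparable to $m$, and
$$\operatorname{osc}W\lesssim mr^2+\sqrt B\,r\le\varepsilon'+\sqrt{\varepsilon'}.$$
Fix a universal $\varepsilon'\le1$ for which this oscillation is at most $\varepsilon_3$.

Let $\pi$ be $r^\alpha$ times the bound for $[\Pi]_x$ in (5.3). Then
$$\pi\le\varepsilon_4(mr^2)^{\alpha/2}\le\varepsilon_4,\qquad\pi^\vartheta\le\varepsilon_4^\vartheta B\,\mathsf w(x)\,r^{\gamma_*}.$$
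For $\varepsilon_4\le\varepsilon_3$, Lemma 4 gives $mr^2\lesssim\pi^\vartheta$.

If $mr^2=\varepsilon'$, the first bound on $\pi$ yields $\varepsilon'\lesssim\varepsilon_4^\vartheta$. Otherwise $r=\min\{1,\frac12\sqrt t\}$, so $mr^2\gtrsim B\mathsf w(x)r^{\gamma_*}$, and the second bound yields $1\lesssim\varepsilon_4^\vartheta$. Both are false for $\varepsilon_4$ small. ∎

### 5.3 Proof of Main Theorem 2

Note that $\mu\le\min\{\gamma,\alpha/2\}$. The letter $C$ now denotes constants that may also depend on $\gamma,K,T$, while $\lesssim$ remains universal.

**Step 1 (supremum bound).** Fix $x_0$, and take $v_0=0$ and $B\ge1$ in Lemma 5. Since $\langle x\rangle\le2\langle x_0\rangle R\,\mathsf w(x)$,
$$K\langle x\rangle^\mu\lesssim KT^\mu\langle x_0\rangle^\mu B^{\mu/2}\,\mathsf w(x)^{\alpha/2}.$$
So (5.3) holds if $B^{(\alpha-\mu)/2}$ is a large universal multiple of $KT^\mu\langle x_0\rangle^\mu$. Evaluating the conclusion at $x=x_0$ gives (1.8).

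**Step 2 (initial layer).** Fix $x_0$ and $r\le1$, and put $K_0=K\langle x_0\rangle^\mu$. On $S_1$, the function $\hat u(t,x)=u(r^2t,x_0+rx)$ and its model satisfy, by (1.7),
$$|\hat u(0,x)-u_0(x_0)|\lesssim K_0r^\gamma\langle x\rangle,\qquad[\hat\Pi]_x\lesssim K_0r^\alpha\langle x\rangle^\mu.$$
Let $B=C_4K_0r^\gamma$ with $C_4$ large and universal, and suppose that $B\le1$. Then the radius $R$ of Lemma 5 on $S_1$ is bounded by a universal constant. Also, since $\gamma\le\alpha\vartheta$,
$$\min\{B^{1/\vartheta},B^{\alpha/2}\}=B^{1/\vartheta}\ge C_4K_0r^\alpha.$$
Thus Lemma 5 applies to $\hat u$, with centre $0$ and $v_0=u_0(x_0)$. It yields
$$\operatorname{osc}_{[0,r^2]\times\bar B_r(x_0)}u\lesssim K_0r^\gamma\qquad\text{if }C_4K_0r^\gamma\le1. \tag{5.4}$$

**Step 3 (Hölder bound).** Fix $\mathbf x$ with $t>0$, and let $r_0=\min\{1,\sqrt t\}$. We have
$$M:=\operatorname{osc}_{Q_{r_0}(\mathbf x)}u\le C\langle x\rangle^{5\mu/\alpha}r_0^\gamma.$$
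If $t\le1$ and $C_4K\langle x\rangle^\mu r_0^\gamma\le1$, this is (5.4). Otherwise it follows from (1.8).

This proves (1.9) for $r_0/4\le r\le r_0$. For smaller $r$, apply (1.5) on $Q_{r_0/2}(\mathbf x)$:
$$\operatorname{osc}_{Q_r(\mathbf x)}u\lesssim(1+M)^N\big(M+K\langle x\rangle^\mu r_0^\alpha\big)(r/r_0)^\alpha\le C\langle x\rangle^{5(N+1)\mu/\alpha}r^\gamma.$$

**Step 4 (stability).** Let $w=u^1-u^2$, and let $E>0$ be any upper bound for the supremum on the right side of (1.10). For a large $R\ge1$, set
$$\theta=\frac{\gamma\vartheta}2,\qquad\mathsf r(x)=(R^2+|x|^2)^{1/2},\qquad W=E\exp\Big(\big(1+(t/T)^\theta\big)\mathsf r(x)\Big).$$
We show that $|w|\le W$ for some $R$ depending only on $d,\alpha,\Lambda,\gamma,K,T$. This gives (1.10) with the constant $e^{2R}$.

Suppose that $\Theta=\sup|w|/W>1$. The supremum is attained at some $\mathbf x$, necessarily with $t>0$. Put
$$m=\partial_t\log W(\mathbf x)=\theta T^{-\theta}t^{\theta-1}\mathsf r(x)\ge\frac\theta T\,\mathsf r(x),\qquad r=\min\big\{\tfrac14\sqrt t,\ m^{-1/2}\big\}.$$
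For $R$ large, $m$ is large and $2r\le1$. On $Q_{2r}(\mathbf x)$, the function $\partial_t\log W$ is comparable to $m$, and $|\nabla\log W|\le2$. Hence $W$ is comparable to $W(\mathbf x)$ there. Since $|\Delta W|\lesssim W$, we also have $\mathcal MW\gtrsim mW(\mathbf x)$ there.

Let $b$ be a large universal multiple of $\Theta W(\mathbf x)$. Then $|w|\le b$ on $Q_{2r}(\mathbf x)$, and $[\Pi^1-\Pi^2]_x\le Ee^{|x|}\le b$. By (1.7), (1.9) and the restriction on $\mu$, condition (3.13) therefore holds on $Q_{2r}(\mathbf x)$ with
$$\pi=C\,\mathsf r(x)^{\gamma/4}r^\gamma.$$
Since $r^2\le1/m$, we have $\pi\le CR^{-\gamma/4}$, which is at most $\varepsilon_2$ for $R$ large. Lemma 3(ii), applied with $\Theta W$ in place of $W$, gives
$$mr^2\lesssim\pi^\vartheta.$$
If $r=m^{-1/2}$, this implies $1\le CR^{-\gamma\vartheta/4}$. If $r=\frac14\sqrt t$, it implies $t^\theta\mathsf r(x)\le Ct^\theta\mathsf r(x)^{1/4}$. Since $\mathsf r\ge R$, both are false for $R$ large. This proves (1.10), and with it uniqueness.

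**Step 5 (existence).** Let $\xi=O(\langle x\rangle^{1/2})$. By (C3), solve (1.4) on $[0,T]\times\bar B_k$ with data $u_0$ on the parabolic boundary. Since $h$ is bounded, the maximum principle bounds these solutions by $C'e^{C't}\langle x\rangle^{1/2}$. Here $C'$ may depend on $\xi$ and $h$, but not on $k$. The Krylov–Safonov estimate up to the initial time and the interior Schauder estimates allow us to pass to the limit along a subsequence. The limit is a solution with datum $u_0$. ∎

*Proof of Corollary 1.* Choose $\gamma\le\gamma_*$ with $u_0\in C^\gamma(\mathbb R^d)$, and an admissible $\mu>0$. Let
$$K_j=1+\|u_0\|_{C^\gamma}+\sup_x\langle x\rangle^{-\mu}[\Pi^j]_x.$$
Bounding the supremum by a sum over $\mathbb Z^d$ shows that $\sup_j\mathbb EK_j^p<\infty$ for $p>d/\mu$.

The supremum on the right side of (1.10) for the pair $(j,l)$ tends to zero in probability. On $|x|\le R$ this is assumed, and the remaining part is at most $(K_j+K_l)\sup_{|x|>R}e^{-|x|}\langle x\rangle^\mu$. Applying (1.10) on the events $\{K_j,K_l\le K\}$ and letting $K\to\infty$, we see that $(u^j)$ is Cauchy in probability in $C(D)$. By (1.8) all moments are bounded, which gives convergence in $L^p$. Interlacing two sequences proves the last assertion. ∎

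## References

- [BDH] I. Bailleul, A. Debussche, M. Hofmanová, *Quasilinear generalized parabolic Anderson model equation*, Stoch. PDE Anal. Comput. 7 (2019).
- [BHK] I. Bailleul, M. Hoshino, S. Kusuoka, *Regularity structures for quasilinear singular SPDEs*, arXiv:2209.05025.
- [BOS] L. Broux, F. Otto, R. Steele, *Multi-index based solution theory to the $\Phi^4$ equation in the full subcritical regime*, arXiv:2503.01621.
- [BSS] L. Broux, H. Singh, R. Steele, *Renormalised models for variable coefficient singular SPDEs*, arXiv:2507.06851.
- [BGN] Y. Bruned, M. Gerencsér, U. Nadeem, *Quasi-generalised KPZ equation*, arXiv:2401.13620.
- [Dav] A. M. Davie, *Differential equations driven by rough paths: an approach via discrete approximation*, Appl. Math. Res. Express (2008).
- [ES] S. Esquivel, F. Schwarzfischer, *A priori bounds for the generalized parabolic Anderson model in the full subcritical regime*, arXiv:2608.22911.
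- [FG] M. Furlan, M. Gubinelli, *Paracontrolled quasilinear SPDEs*, Ann. Probab. 47 (2019).
- [Ger] M. Gerencsér, *Nondivergence form quasilinear heat equations driven by space-time white noise*, Ann. Inst. H. Poincaré Anal. Non Linéaire 37 (2020).
- [GH] M. Gerencsér, M. Hairer, *A solution theory for quasilinear singular SPDEs*, Comm. Pure Appl. Math. 72 (2019).
- [Hai] M. Hairer, *A theory of regularity structures*, Invent. Math. 198 (2014).
- [HL] M. Hairer, C. Labbé, *A simple construction of the continuum parabolic Anderson model on $\mathbf R^2$*, arXiv:1501.00692.
- [KS] N. V. Krylov, M. V. Safonov, *A certain property of solutions of parabolic equations with measurable coefficients*, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).
- [Lie] G. M. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.
- [LOTT] P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, *A diagram-free approach to the stochastic estimates in regularity structures*, Invent. Math. 237 (2024).
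- [MW] A. Moinat, H. Weber, *Space-time localisation for the dynamic $\Phi^4_3$ model*, Comm. Pure Appl. Math. 73 (2020).
- [OSSW] F. Otto, J. Sauer, S. Smith, H. Weber, *A priori bounds for quasi-linear SPDEs in the full sub-critical regime*, arXiv:2103.11039.
- [OW1] F. Otto, H. Weber, *Quasilinear SPDEs via rough paths*, Arch. Ration. Mech. Anal. 232 (2019).
- [OW2] F. Otto, H. Weber, *Quasi-linear SPDEs in divergence form*, Stoch. PDE Anal. Comput. 7 (2019).
- [SS] J. Sauer, R. Steele, *Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime*, arXiv:2609.09096.
- [Tem] M. Tempelmayr, *Characterizing models in regularity structures: a quasilinear case*, arXiv:2303.18192.
- [TW] M. Tempelmayr, H. Weber, *A priori bounds for stochastic porous media equations via regularity structures*, arXiv:2507.03575.
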